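# Critical elliptic equations above the geometric threshold: growth of the energy function and infinitely many positive solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Felli, Hebey and Robert proved that on a conformally flat closed manifold the least energy of a positive solution of $(\Delta+\alpha/2)^2u=u^{(n+4)/(n-4)}$ tends to infinity with $\alpha$. We remove conformal flatness and obtain the optimal rate $\sqrt\alpha$. We then prove a converse to the known compactness theorems. Consider a critical equation of order $2m$ with positive Green function, in dimension $n\ge 2m+2$. If its operator exceeds the conformally covariant one at a single point, then its set of positive solutions is infinite and noncompact. No symmetry or nondegeneracy is assumed. The same proof shows that the Lin–Ni conjecture fails in every smooth bounded domain of dimension $n\geq4$, for every value of the parameter.

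## 1. Results

Manifolds are smooth and connected, $\Delta=-\operatorname{div}\nabla$, and $S_g$ is the scalar curvature. A *solution* is always smooth and positive. For an equation of order $2m<n$ we write
$$2^*=\frac{2n}{n-2m},\qquad p=2^*-1,\qquad E(u)=\int u^{2^*}.$$

### 1.1 The energy function

On a closed manifold $(M,g)$ of dimension $n\ge5$, consider
$$\Delta^2u+\alpha\Delta u+au=u^{\frac{n+4}{n-4}},\qquad \alpha>0,\quad 0<a\le\alpha^2/4. \tag{1}$$
Let $E_{\min}(\alpha)$ be the infimum of the energies of solutions when $a=\alpha^2/4$.

Felli, Hebey and Robert [FHR] proved that if $g$ is conformally flat, the least energy of (1) tends to infinity as $a/\alpha\to\infty$. Their proof gives no rate. For general metrics, the results I know treat a single bubble (Hebey [H1], and Carletti [Ca] in higher order) and give a lower bound that does not grow with $\alpha$.

**Theorem 1.** *On every closed $(M,g)$ with $n\ge5$ there is $c=c(M,g)>0$ such that every solution of (1) satisfies*
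$$E(u)\ge c\sqrt{a/\alpha}-1 .$$
*In particular $E_{\min}(\alpha)\ge c'\sqrt\alpha$ for large $\alpha$. If $(M,g)$ has an isometric circle action without fixed points, then also $E_{\min}(\alpha)\le C\sqrt\alpha$ for large $\alpha$.*

The last case includes the two model families of [FHR], odd-dimensional spheres and products $S^1\times N$.

### 1.2 Noncompactness above the threshold

Put $c_n=\frac{n-2}{4(n-1)}$ and let $\Delta+h$ be coercive. The following is known for $\Delta u+hu=u^{(n+2)/(n-2)}$.

- If $h<c_nS_g$ everywhere, the solution set is compact (Li–Zhu [LZ] for $n=3$, Druet [D2] in general).
- If $n\ge4$, $n\neq6$ and $h\ne c_nS_g$ everywhere, solutions of bounded energy are uniformly bounded (Druet [D1]; see [RV, Theorem 1.1]). Fourth-order results of this kind are in [HRW].
- On the round sphere with constant $h>c_nS_g$, there are solutions of unbounded energy (Chen–Wei–Yan [CWY] for $n\ge5$, Vétois–Wang [VW] for $n=4$). These constructions use symmetry.
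- There is always at least one solution. Bahri and Brezis [BB] proved this for $n\le5$, and Chen and Ma [CM] recently proved it in all dimensions.

We work in every order. Let
$$P=\Delta^m+\sum_{l<m}(\nabla^l)^*A_l\nabla^l,$$
where the $A_l$ are smooth symmetric endomorphisms of the bundles of $l$-tensors. Let $P_g$ be the conformally covariant operator of order $2m$ [GJMS]. It is the conformal Laplacian if $m=1$ and the Paneitz–Branson operator if $m=2$.

The difference $P-P_g$ has order at most $2m-2$. Let $\sigma(x,\zeta)$ be its symbol of that order, with the convention that $\Delta$ has symbol $|\zeta|^2$. Define
$$\kappa(x)=\text{the average of }\sigma(x,\zeta)\text{ over }|\zeta|=1 .$$

**Theorem 2.** *Let $M$ be closed and $n\ge2m+2$. Suppose that $P$ is coercive, that its Green function is positive, and that $\kappa>0$ at some point. Then $Pu=u^p$ has a sequence of solutions with $\max u_j\to\infty$.*

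**Corollary 3.** *Let $(M,g)$ be closed.*

1. *Let $n\ge4$ and $h\in C^\infty(M)$, with $\Delta+h$ coercive and $h>c_nS_g$ somewhere. Then the solution set of $\Delta u+hu=u^{(n+2)/(n-2)}$ is infinite and noncompact. If $h>c_nS_g$ everywhere and $n\ne6$, the energy is unbounded on it.*
2. *If $n\ge6$ and $\alpha>\frac{n^2-2n-4}{2n(n-1)}\min S_g$, the solution set of (1) is infinite and noncompact.*
3. *Let $n\ge4$. The equation $\Delta u+\lambda u=u^{(n+2)/(n-2)}$ has only the constant solution for all small $\lambda>0$ if and only if $S_g>0$ everywhere.*

*Proof.* In part 1, $\kappa=h-c_nS_g$, and the last assertion follows from [D1].

In part 2, the formula for the Paneitz–Branson operator [FHR, §7] gives $\kappa=\alpha-\frac{n^2-2n-4}{2n(n-1)}S_g$. The Green function is positive because the operator factors as $(\Delta+b_1)(\Delta+b_2)$ with $b_1,b_2>0$.

In part 3, sufficiency is known [D2, H2]. If $\min S_g\le0$, part 1 applies for every $\lambda>0$. ∎

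Part 3 answers a question of Brezis and Li [BL], who proved uniqueness for small $\lambda$ on every closed 3-manifold. Thizy [Th] had given counterexamples in dimensions 4 and 5 with negative curvature.

### 1.3 The Lin–Ni problem

Let $\Omega\subset\mathbb R^n$ be a smooth bounded domain. Lin and Ni [LN] asked whether
$$\Delta u+\lambda u=u^{\frac{n+2}{n-2}}\ \text{ in }\Omega,\qquad \partial_{\mathbf n} u=0\ \text{ on }\partial\Omega \tag{2}$$
has only the constant solution when $\lambda>0$ is small.

This is true for convex domains when $n=3$ [Z, WX]. It is true among solutions of bounded energy when $n=3$ or $n\ge7$ and the boundary has positive mean curvature [DRW]. It is false for $n=4,5,6$ [RW, WXY]. In certain symmetric domains, including balls with $n\ge4$, there are infinitely many solutions for each $\lambda$ [WWY1, WWY2].

To my knowledge the question was open for general domains with $n\ge7$. So was infinite multiplicity for fixed $\lambda$ in general domains of any dimension $n\geq 4$.

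**Theorem 4.** *For every smooth bounded domain $\Omega\subset\mathbb R^n$, $n\ge4$, and every $\lambda>0$, problem (2) has a sequence of solutions with $\max u_j\to\infty$.*

By [BL] and [Z], the second-order statements of Theorems 2 and 4 are false for $n=3$. I do not prove that $E(u_j)\to\infty$ beyond the case in Corollary 3. Nor do I prove the upper bound of Theorem 1 for general metrics.

### 1.4 Methods and credit

The obstacle in Theorem 1 is that a general metric has no local dilations to use in a Pohozaev identity. We construct a vector field, adapted to the solution, that is almost a dilation at all concentration points and all scales at once (Lemma 2.3). No decomposition into bubbles is needed.

Theorems 2 and 4 belong to the circle of ideas of Bahri and Coron [BC]. Two ingredients appear in the existence proof of Chen and Ma [CM]: configurations of points in a common fibre of a map to $\mathbb R^{n-1}$, and an energy bound under equal local masses. The count on a binary tree is of the kind used by Gromov [Gr].

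The argument of [CM] assumes that there is no solution at all. Here a quantitative barrier (Proposition 5.1) lets us work in the presence of other solutions. We find a critical level strictly above the energy of $k$ bubbles and within $O(k^{-1/n})$ of it, which forces noncompactness. The test function estimate (Proposition 4.2) holds in every order and up to a boundary.

## 2. Proof of Theorem 1

In this section $m=2$, and constants depend only on $(M,g)$. Let $u$ solve (1), and write the operator as $(\Delta+b_1)(\Delta+b_2)$ with $\alpha>b_1\ge b_2>0$. By the maximum principle the functions $v_i=(\Delta+b_i)u$ satisfy $v_1\ge v_2>0$. Put
$$A=\int|\nabla u|^2+\alpha u^2 .$$
Since $|\Delta u|\le v_2+b_2u$, we have
$$\int uv_i\le A,\qquad\int u|\Delta u|\le2A,\qquad\int v_2^2\le\int v_1v_2=E(u). \tag{3}$$
Define $\ell=u^{-2/(n-4)}$ and the positive 1-Lipschitz function
$$\rho(x)=\min\Big\{1,\ \min_y\big(d(x,y)+\ell(y)\big)\Big\}.$$

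**Lemma 2.1.** *There are $s_*\in(0,1)$ and $C$ with the following property. With $N=1+CE(u)$, for each $s\le s_*$ the set $\{\rho\le s\}$ is covered by at most $N$ closed balls of radius $7s$.*

*Proof.* We claim that $\ell(y)\le s$ implies
$$\int_{B(y,3s)}(u^{2^*}+v_2^2)\ge\varepsilon_0>0 .$$

If $B(y,\ell(y))$ contains a point where $\ell<\ell(y)/2$, move to that point and repeat. The process ends at some $y'$ with $d(y,y')\le 2s$, $t=\ell(y')\le s$, and $\ell\ge t/2$ on $B(y',t)$.

In the metric $t^{-2}g$, the functions $\tilde u=t^{(n-4)/2}u$ and $\tilde v=t^{n/2}v_2$ satisfy, on the unit ball,
$$\tilde u(y')=1,\qquad \tilde u\le C,\qquad\Delta\tilde u\le\tilde v,\qquad\Delta\tilde v\le\tilde u^p\le C .$$
The integral in the claim is invariant under this scaling, so we may assume $\int_{B_1}\tilde v^2\le1$. The local maximum estimate for subsolutions gives $\tilde v\le C$ on $B_{1/2}$. Applied to $\tilde u$, it then gives
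$$1\le C\Big(r^{-n}\int_{B_r}\tilde u^{2^*}\Big)^{1/2^*}+Cr^2\qquad(r\le 1/2).$$
Fixing a small $r$ proves the claim.

By (3), a maximal $6s$-separated subset of $\{\ell\le s\}$ has at most $2E(u)/\varepsilon_0$ points. Every point of $\{\rho\le s\}$ lies within $7s$ of one of them. ∎

**Lemma 2.2.** $\displaystyle\int\rho^2\big(|\nabla^2u|^2+\alpha|\nabla u|^2+au^2+u^{2^*}\big)\le CA.$

*Proof.* We start with a pointwise comparison of the type used by Souplet [So]. Put $q=(p+1)/2$ and $w=v_1-q^{-1/2}u^q$. Since $\Delta u^q\le qu^{q-1}(v_1-b_1u)$,
$$(\Delta+b_2)w\ge u^p-q^{1/2}u^{q-1}v_1+q^{-1/2}(qb_1-b_2)u^q\ge-q^{1/2}u^{q-1}w .$$
Hence $w\ge0$. Also $\rho^2\le\ell^2=u^{1-q}$, so
$$\int\rho^2u^{2^*}\le\int u^{q+1}\le q^{1/2}\int uv_1\le CA .$$

Since $\rho$ is 1-Lipschitz, a Whitney partition of unity gives a smooth $\phi\asymp\rho^2$ with $|\nabla\phi|\le C\rho$ and $|\nabla^2\phi|\le C$. Testing (1) with $\phi u$ gives
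$$\int\phi\big((\Delta u)^2+\alpha|\nabla u|^2+au^2\big)
=\int\Big(\phi u^{2^*}-u\,\Delta u\,\Delta\phi+(2\Delta u-\alpha u)\langle\nabla\phi,\nabla u\rangle\Big).$$
By (3) and Young's inequality, the right side is at most $CA$ plus half the left side. Finally, integration by parts gives
$$\int\phi|\nabla^2u|^2\le\int\phi(\Delta u)^2+C\int\big(\rho|\nabla u||\nabla^2u|+|\nabla u|^2\big),$$
and Young's inequality finishes the proof. ∎

**Lemma 2.3 (an almost dilation).** *There is a smooth vector field $X$ on $M$ such that $T=\mathcal L_Xg-2g$ satisfies*
$$|T|\le CN^2\rho^2,\qquad|\nabla T|\le CN^2\rho .$$

*Proof.* Fix $L_0\le s_*$ with $10L_0$ less than the convexity radius. Put $L_l=2^{-l}L_0$ and $s_l=L_l/(100N)$. Let $\mathcal P_l$ be a maximal $L_l$-separated subset of $M$.

*Step 1: partitions of unity that are constant near the concentration set.* Let $b\in\mathcal P_l$. By Lemma 2.1, the values of $d(b,\cdot)$ on $\{\rho\le s_l\}$ lie in at most $N$ intervals of length $14s_l$. Remove the $2s_l$-neighbourhoods of these intervals from $[L_l+s_l,2L_l-s_l]$. The remaining set $J$ has measure at least $L_l/2$.

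Let $f$ be a mollification of $\mathbf 1_J/|J|$ at scale $s_l$, and set
$$\psi_{l,b}(x)=\int_{d(b,x)}^\infty f,\qquad \eta_{l,b}=\psi_{l,b}\Big/\sum_{b'\in\mathcal P_l}\psi_{l,b'} .$$
The denominator is at least 1, and the supports have bounded overlap. So $(\eta_{l,b})_b$ is a smooth partition of unity with $\operatorname{supp}\eta_{l,b}\subset\overline B(b,2L_l)$, and
$$|\nabla\eta_{l,b}|\le \frac C{L_l},\qquad|\nabla^2\eta_{l,b}|\le \frac{CN}{L_l^2},\qquad\nabla\eta_{l,b}=0\ \text{ on }\{\rho<s_l\}. \tag{4}$$
The point of the construction is that the first bound contains no factor $N$.

Call $\mathbf b=(b_0,\dots,b_l)$, with $b_i\in\mathcal P_i$, an *$l$-chain* if $\eta_{\mathbf b}=\prod_i\eta_{i,b_i}\not\equiv0$. Then $d(b_i,b_0)\le4L_0$ and $d(b_i,b_{i-1})\le6L_i$. Summing over $l$-chains, the product rule and (4) give
$$\sum\eta_{\mathbf b}=1,\qquad\sum|\nabla\eta_{\mathbf b}|\le \frac C{L_l},\qquad\sum|\nabla^2\eta_{\mathbf b}|\le \frac{CN}{L_l^2}. \tag{5}$$

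*Step 2: local fields.* To each chain we attach a field $X_{\mathbf b}$ on $B(b_0,10L_0)$. It will be a polynomial of degree at most two in normal coordinates $z$ at $b_0$. We require that $T_{\mathbf b}=\mathcal L_{X_{\mathbf b}}g-2g$ and its first derivatives vanish at $b_l$. For $l=0$ take $X_{\mathbf b}=z^i\partial_i$.

Let $\mathbf b'=(b_0,\dots,b_{l-1})$, and suppose that the coefficients of $X_{\mathbf b'}$ are bounded by $K_{l-1}\ge1$. By Taylor's formula at $b_{l-1}$,
$$|T_{\mathbf b'}(b_l)|\le CK_{l-1}L_l^2,\qquad|\partial T_{\mathbf b'}(b_l)|\le CK_{l-1}L_l .$$
Put $X_{\mathbf b}=X_{\mathbf b'}+Q$, where $Q=Q_{\mathbf b}$ is a quadratic field vanishing at $b_l$, chosen as follows. Recall that
$$(\mathcal L_Qg)_{ij}=Q^k\partial_kg_{ij}+g_{kj}\partial_iQ^k+g_{ik}\partial_jQ^k .$$
The choice $\partial_iQ^k=-\frac12g^{kj}(T_{\mathbf b'})_{ij}$ at $b_l$ makes $T_{\mathbf b}(b_l)=0$. The condition $\partial T_{\mathbf b}(b_l)=0$ then takes the form
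$$g_{kj}\partial_{hi}Q^k+g_{ik}\partial_{hj}Q^k=Y_{hij},\qquad Y_{hij}=Y_{hji}=O(K_{l-1}L_l).$$
It is solved by $g_{kj}\partial_{hi}Q^k=\frac12(Y_{hij}+Y_{ihj}-Y_{jhi})$.

We may therefore take $K_l=(1+CL_l)K_{l-1}$, which is bounded in $l$. Consequently, on $\overline B(b_l,2L_l)$,
$$|\nabla^iQ_{\mathbf b}|\le CL_l^{3-i}\quad(i\le2),\qquad|\nabla^iT_{\mathbf b}|\le CL_l^{2-i}\quad(i\le1). \tag{6}$$

*Step 3: gluing.* Let $X^l=\sum\eta_{\mathbf b}X_{\mathbf b}$, summed over $l$-chains. Then $X^l-X^{l-1}=\sum\eta_{\mathbf b}Q_{\mathbf b}$. By (5) and (6),
$$|\nabla(X^l-X^{l-1})|\le CL_l^2,\qquad|\nabla^2(X^l-X^{l-1})|\le CNL_l . \tag{7}$$
Take $X=X^{l_*}$, where $s_{l_*}<\min\rho$.

Suppose $s_{l+1}\le\rho(x)<s_l$. By (4), the weights of all $l$-chains are constant near $x$. Hence $\mathcal L_{X^l}g-2g=\sum\eta_{\mathbf b}T_{\mathbf b}$ near $x$. Using (6), and summing (7) over the later levels, we get
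$$|T(x)|\le CL_l^2,\qquad |\nabla T(x)|\le CNL_l .$$
Since $L_l\le200N\rho(x)$, these are the required bounds.

If $\rho(x)\ge s_0$, then $N\rho(x)\ge L_0/100$, and the global bounds $|T|\le C$, $|\nabla T|\le CN$ suffice. ∎

*Proof of the lower bound.* Let
$$I_g(u)=\int\Big(\tfrac12\big((\Delta u)^2+\alpha|\nabla u|^2+au^2\big)-\tfrac1{2^*}u^{2^*}\Big)dv_g,\qquad \mathcal V(T)=\frac d{dt}\Big|_{t=0}I_{g+tT}(u).$$
The functional is invariant under diffeomorphisms acting on both $g$ and $u$, and $u$ is a critical point. Hence $\mathcal V(\mathcal L_Xg)=0$. Scaling the metric, and using (1) tested with $u$, gives
$$\mathcal V(2g)=\alpha\int|\nabla u|^2+2a\int u^2\ge\frac{2a}\alpha A .$$

The variation of $\Delta_gu$ in the direction $T$ is bounded by $C(|T||\nabla^2u|+|\nabla T||\nabla u|)$. For the tensor $T$ of Lemma 2.3, Lemma 2.2 therefore gives
$$\mathcal V(2g)=-\mathcal V(T)\le C\int|T|\big(|\nabla^2u|^2+\alpha|\nabla u|^2+au^2+u^{2^*}\big)+C\int|\nabla T||\nabla u||\nabla^2u|\le CN^2A .$$
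Thus $a/\alpha\le C(1+E(u))^2$.

*Proof of the upper bound.* Functions invariant under the circle action depend locally on $n-1$ variables. The invariant subspace of $H^2$ therefore embeds compactly in $L^{2^*}$. So the quotient $\|(\Delta+\frac\alpha2)u\|_2^2/\|u\|_{2^*}^2$ attains its minimum $Y$ on this subspace.

Replacing a minimizer $u$ by $(\Delta+\frac\alpha2)^{-1}|(\Delta+\frac\alpha2)u|\ge|u|$, we may take it positive. By symmetric criticality, a multiple of it is a solution, of energy $Y^{n/4}$.

Test the quotient with a cutoff function of $\sqrt\alpha\,\operatorname{dist}(\cdot,\mathcal O)$, where $\mathcal O$ is an orbit. Its support has volume $V\asymp\alpha^{-(n-1)/2}$, and we get $Y\le C\alpha^2V^{4/n}$. Hence $Y^{n/4}\le C\sqrt\alpha$. ∎

## 3. The setting for Theorems 2 and 4

We treat two cases together.

- **(C)** The setting of Theorem 2.
- **(N)** $M=\overline\Omega$, $m=1$, $P=\Delta+\lambda$ with the Neumann condition, and $\kappa\equiv\lambda$.

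Let $H=H^m(M)$, with the norm $\|\cdot\|$ and inner product $\langle\cdot,\cdot\rangle$ given by the quadratic form of $P$. The Green function satisfies
$$G(x,y)\asymp d(x,y)^{2m-n}. \tag{8}$$
In case (C) this follows from positivity and the asymptotics of $G$ on the diagonal. In case (N) it follows from the two-sided Gaussian bounds for the Neumann heat kernel.

### 3.1 Standard facts

Let $B(z)=c_{n,m}(1+|z|^2)^{-(n-2m)/2}$ solve $\Delta^mB=B^p$ on $\mathbb R^n$. Put
$$B_\mu=\mu^{-(n-2m)/2}B(\cdot/\mu),\qquad \beta=\int B^{2^*},\qquad S=\beta^{2m/n}.$$

**(F1)** On $\mathbb R^n$ we have $\|\nabla^mf\|_2^2\ge S\|f\|_{2^*}^2$. A normalized optimizing sequence lies at distance $o(1)$ in $\dot H^m$ from the multiples of translates of the $B_\mu$ [Lie, Lio]. If $f_j\rightharpoonup0$ in $H$, with supports in a fixed compact subset of the interior of $M$, then $\|f_j\|^2\ge S\|f_j\|_{2^*}^2-o(1)$ (see [Ma, §3]).

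**(F2)** There is $\gamma>0$ such that
$$p\int B^{p-1}f^2\le(1-\gamma)\|\nabla^mf\|_2^2$$
whenever $f$ is $\dot H^m$-orthogonal to $B$, to each $\partial_iB$, and to $\partial_\mu B_\mu|_{\mu=1}$. This is the stereographic image of the spectrum of $P_g$ on $S^n$. Its eigenvalues $\Gamma(l+\frac n2+m)/\Gamma(l+\frac n2-m)$ increase strictly with $l$, and the first two have ratio $p$.

**(F3)** (Struwe's decomposition.) Let $u_j\ge0$ be bounded in $H$, with $Pu_j-u_j^p\to0$ in $H'$. Then along a subsequence $E(u_j)\to E(u_\infty)+\beta d$, where $u_\infty$ is zero or a solution. In case (C), $d$ is a nonnegative integer [Ma, Theorem 1.2]. In case (N), $2d$ is a nonnegative integer, since a boundary profile is half of a bubble [GP, PT].

For $u\in H$ with $u_+\not\equiv0$, define
$$\mathcal E(u)=\frac1\beta\left(\frac{\|u\|^2}{\|u_+\|_{2^*}^2}\right)^{n/2m},\qquad \nu_u=\frac{u_+^{2^*}\,dv_g}{\int u_+^{2^*}} .$$
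Both are unchanged when $u$ is multiplied by a positive constant. The functional $\mathcal E$ is $C^2$, and $\mathcal E(u)=E(u)/\beta$ for solutions.

**Lemma 3.1.** *Every Palais–Smale level of $\mathcal E$ on the unit sphere of $H$ lies in $\frac12\mathbb Z$, or in $\mathcal E(u)+\frac12\mathbb Z$ for some solution $u$.*

*Proof.* Rescale the sequence so that $\|u_j\|^2=\int(u_j)_+^{2^*}$. This common value is $\beta\mathcal E(u_j)$, and $Pu_j-(u_j)_+^p\to0$ in $H'$. The functions $P^{-1}((u_j)_+^p)$ are nonnegative and differ from $u_j$ by $o(1)$ in $H$. Apply (F3) to them. ∎

The main step in the proofs of Theorems 2 and 4 is the following.

**Theorem 3.2.** *There is $C$ such that, for every sufficiently large power of two $k$, some solution $u$ has*
$$\mathcal E(u)\in\tfrac12\mathbb Z+(0,Ck^{-1/n}] .$$

*Proof of Theorems 2 and 4.* Theorem 3.2 gives solutions $u_j$ for which the fractional part of $2\mathcal E(u_j)$ is positive and tends to zero.

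Suppose that a subsequence is uniformly bounded. By elliptic estimates, a further subsequence converges in $C^{2m,1/2}$ to some $u\ge0$. Coercivity bounds $E(u_j)$ from below, so $u\not\equiv0$. Then $u>0$ by (8).

Near $u$, the map $w\mapsto Pw-w^p$ is a real-analytic Fredholm map between Hölder spaces. Lyapunov–Schmidt reduction identifies the nearby solutions with the critical points of a real-analytic function of finitely many variables. The value of this function at a solution $w$ is $\frac mnE(w)$.

By the Łojasiewicz gradient inequality, all sufficiently close critical points have the same value. Hence $\mathcal E(u_j)$ is eventually constant along the subsequence, a contradiction. ∎

### 3.2 A map with short fibres

We fix a continuous map $\pi:M\to\mathbb R^{n-1}$ and an interior point $x_0$ with the following properties.

- Each fibre of $\pi$ is contained in a bounded number of arcs of bounded length.
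- $\kappa(x_0)>0$.
- In a smooth chart $z$ centred at $x_0$, $\pi(z)=(z_1,\dots,z_{n-1})$.

In case (N), take a linear projection.

In case (C), take a smooth triangulation. Send its vertices to points in general position in $\mathbb R^{n-1}$, and extend affinely. On each $n$-simplex the map has rank $n-1$, so its fibres there are segments. Choose $x_0$ in the interior of an $n$-simplex with $\kappa(x_0)>0$, and translate so that $\pi(x_0)=0$.

### 3.3 Bubbles

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$.

In case (C), choose metrics $g_\xi=\Lambda_\xi^{4/(n-2m)}g$, smooth in $\xi\in M$, with $\Lambda_\xi(\xi)=1$ and $\operatorname{Ric}_{g_\xi}(\xi)=0$. For instance, take $g_\xi=e^{2f}g$, where $f$ equals $\frac12\operatorname{Sch}_\xi(\exp_\xi^{-1}\cdot,\exp_\xi^{-1}\cdot)$ near $\xi$ and $\operatorname{Sch}$ is the Schouten tensor. In case (N), take $\Lambda_\xi=1$ and use the Euclidean distance.

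Write $r=d_{g_\xi}(\xi,\cdot)$. Fix a small $r_0$, with $4r_0<d(x_0,\partial\Omega)$ in case (N). Set
$$W=W_{\xi,\mu}=\Lambda_\xi\,\chi(r/r_0)B_\mu(r),\qquad R=PW-W^p,\qquad\overline W=\mu^{\frac{n-2m}2}(\mu+r)^{2m-n}.$$
Here $R$ is computed pointwise. Let $\vartheta(\mu)=\mu^2$ if $n>2m+2$, and $\vartheta(\mu)=\mu^2\log(1/\mu)$ if $n=2m+2$.

**Lemma 3.3.** *As $\mu\to0$, uniformly in $\xi\in M$,*
$$|R|\le C(\mu+r)^{2-2m}\overline W,\qquad\int W^{2^*}\le\beta+C\mu^3 .$$
*If $\xi\in\partial M$, then $\int W^{2^*}\le\beta/2+C\mu$. Uniformly for $\xi$ near $x_0$,*
$$\int W^{2^*}=\beta+O(\mu^3),\qquad\|W\|^2\ge\beta+c\,\vartheta(\mu),\qquad\|R\|_{\frac{2n}{n+2m}}^2+\mu^{n-2m}=o(\vartheta(\mu)),$$
*and $\int(W+W^p+|R|)=O(\mu^{(n-2m)/2})$.*

*Proof.* Put $P^\xi=\Lambda_\xi^{-p}P\Lambda_\xi$. By conformal covariance, $P^\xi-P_{g_\xi}$ has order at most $2m-2$ and has symbol $\sigma(\xi,\cdot)$ at $\xi$.

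The symbol of order $2m-2$ of $P_{g_\xi}-\Delta_{g_\xi}^m$ is, by homogeneity, an invariant expression linear in the curvature tensor. It depends on only one covector, so it involves only the Ricci tensor. It therefore vanishes at $\xi$.

In $g_\xi$-normal coordinates the volume density is $1+O(r^3)$. Let $\Delta_0$ be the Euclidean Laplacian. For radial $f$,
$$(\Delta_{g_\xi}-\Delta_0)f=-\big(z\cdot\partial\log\sqrt{\det g_\xi}\big)\,f'/r .$$
We use this identity in
$$\Delta_{g_\xi}^m-\Delta_0^m=\sum_i\Delta_{g_\xi}^i(\Delta_{g_\xi}-\Delta_0)\Delta_0^{m-1-i},$$
together with $|\partial^iB_\mu|\le C(\mu+r)^{-i}B_\mu$. The result is
$$\Lambda_\xi^{-p}R=\mathbf 1_{\{r<r_0\}}\,\sigma(\xi,D)B_\mu+O\big((\mu+r)^{3-2m}\overline W\big), \tag{9}$$
where $\sigma(\xi,D)$ is the constant coefficient operator with symbol $\sigma(\xi,\cdot)$. This proves the pointwise bound on $R$.

Integrating that bound gives
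$$\|R\|_{2n/(n+2m)}^2=O(\mu^{n-2m}+\mu^4\log^2\mu)=o(\vartheta(\mu)).$$
The bounds on $\int W^{2^*}$ and the $L^1$ bound also follow by direct integration, since $\Lambda_\xi^{2^*}dv_g=dv_{g_\xi}$.

For $\xi$ near $x_0$ we have $\|W\|^2=\int W^{2^*}+\int WR$. Insert (9) and average $\sigma(\xi,\cdot)$ over rotations. This gives
$$\int WR=\kappa(\xi)\,\mu^2\int_{|z|<r_0/\mu}B\,\Delta_0^{m-1}B\,dz+o(\vartheta(\mu)).$$
The function $\Delta_0^{m-1}B$ is the Newtonian potential of $B^p$, so it is positive and comparable to $(1+|z|)^{2-n}$. The main term is therefore comparable to $\vartheta(\mu)$. ∎

## 4. Test functions

In this section constants do not depend on $k$. For $\xi\in M$ put
$$U_{\xi,\mu}=P^{-1}(W_{\xi,\mu}^p)>0,\qquad q_{\xi,\mu}=\big(W_{\xi,\mu}^p/U_{\xi,\mu}\big)^{n/2m}.$$

**Lemma 4.1.** *We have $U\asymp\overline W$ and $\int q\le\int W^{2^*}+C\mu$. Moreover $q\ge c\mu^n(\mu+r)^{-2n}$ on $\{r\le r_0\}$.*

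*Proof.* The estimate $U\asymp\overline W$ follows from (8) by direct integration. It implies the lower bound on $q$, because $q=W^{2^*}(W/U)^{n/2m}$.

For the integral bound we use Giraud's inequality. If a measure $\varsigma$ gives mass at most $Cs^e$ to balls of radius $s$, and $0<a,b<e<a+b$, then
$$\int d(x,\cdot)^{-a}\big(\mu+d(\xi,\cdot)\big)^{-b}d\varsigma\le C\big(\mu+d(x,\xi)\big)^{e-a-b}.$$
Green's formula reads
$$(W-U)(x)=\int_MG(x,\cdot)R+\int_{\partial M}G(x,\cdot)\,\partial_{\mathbf n}W .$$

We have $|R|\le C\mu^{(n-2m)/2}(\mu+r)^{1-n}$. Taking $(e,a,b)=(n,n-2m,n-1)$ shows that the first integral is $O((\mu+r)\overline W)$.

In case (N), the uniform exterior ball condition gives $(z-\xi)\cdot\mathbf n(z)\ge-C|z-\xi|^2$ for $z\in\partial\Omega$ and $\xi\in\overline\Omega$. Since $W$ is radially nonincreasing, $\partial_{\mathbf n}W\le C\overline W$. Now take $(e,a,b)=(n-1,n-2,n-2)$, which is allowed because $n\ge4$. This shows that the second integral is at most $C(\mu+r)\overline W$.

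Thus $W/U\le1+C(\mu+r)$, and
$$\int q\le\int W^{2^*}\big(1+C(\mu+r)\big)\le\int W^{2^*}+C\mu .\qquad∎$$

Let $\Sigma_k=\{\tau\in[0,1]^k:\sum\tau_i=1\}$ and $\bar\mu=k^{-1-1/n}$. For $x\in M^k$, $\tau\in\Sigma_k$ and $0<\mu\le\bar\mu$, put
$$F(x,\tau,\mu)=\sum_{i=1}^k\tau_i^{1/2^*}U_{x_i,\mu}.$$
This map is continuous into $H$. It is invariant under permutations of the pairs $(x_i,\tau_i)$.

**Proposition 4.2.** *There is $C_0$ such that the following hold for all large $k$.*

1. $\mathcal E(F)\le k+C_0k\mu$.
2. $\mathcal E(F)<k$ *if some $\tau_i=0$, or some $x_i\in\partial M$, or two of the $x_i$ coincide.*
3. $\mathcal E(F)<k$ *if $\mu=\bar\mu$ and $\pi(x_1)=\dots=\pi(x_k)$.*

*Proof.* Write $q_i=q_{x_i,\mu}$ and $\hat q=\max\{q_i:\tau_i>0\}$. Since $PU_{x_i,\mu}=q_i^{2m/n}U_{x_i,\mu}$, we have $PF\le \hat q^{\,2m/n}F$ pointwise. By Hölder's inequality,
$$\|F\|^2\le\Big(\int\hat q\Big)^{2m/n}\|F\|_{2^*}^2,\qquad\text{that is,}\qquad\beta\,\mathcal E(F)\le\int\hat q. \tag{10}$$

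Bound $\hat q$ by the sum of the distinct $q_i$ with $\tau_i>0$, and use Lemmas 3.3 and 4.1. This proves part 1. In the cases of part 2 it gives $\mathcal E(F)\le k-\frac12+C_0k^{-1/n}<k$.

For part 3, cover the fibre by at most $k/2$ disjoint sets of diameter at most $C/k$. Pair off the indices within each set. This gives at least $k/4$ disjoint pairs $\{i,j\}$ with $d(x_i,x_j)\le C/k$.

For each such pair, $\min(q_i,q_j)\ge c\bar\mu^nk^{2n}$ on $B(x_i,1/k)$. Hence $\int\min(q_i,q_j)\ge c(k\bar\mu)^n=c/k$. Since $\max(q_i,q_j)=q_i+q_j-\min(q_i,q_j)$, inequality (10) gives
$$\mathcal E(F)\le k+C_0k^{-1/n}-c'<k .\qquad∎$$

## 5. The barrier

From now on $k=2^J$ is fixed and large, and new constants may depend on $k$.

Consider the rooted binary tree of depth $J$, and label its leaves $1,\dots,k$. Let $K$ be the set of families $\omega=(\omega_v)$ of unit vectors in $\mathbb R^n$, indexed by the non-root vertices, such that siblings carry opposite vectors. Thus $K\cong(S^{n-1})^{k-1}$.

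The automorphism group $\mathcal G$ of the tree has order $2^{k-1}$ and acts on $K$. The action is free, because every nontrivial automorphism exchanges some pair of siblings.

Let $v(i,l)$ be the vertex at depth $l$ on the path from the root to leaf $i$. In the chart at $x_0$, put
$$y_i(\omega)=r_1\sum_{l=1}^J3^{-l}\omega_{v(i,l)} .$$
Here $r_1$ is so small that the ball $|z|\le 2r_1$ lies in the chart and in the neighbourhood of $x_0$ from Lemma 3.3. The points $y_i(\omega)$ have mutual distances at least $r_13^{-J}$, and $\mathcal G$ permutes them.

Let $r_2=r_13^{-J}/10$ and $\chi_i(z)=\chi(|z-y_i(\omega)|/r_2)$. These cutoffs have disjoint supports. For a probability measure $\nu$ on $M$, define
$$w_i=\int\chi_i\,d\nu,\qquad b_i=\int\chi_i\,(z-y_i)\,d\nu\in\mathbb R^n,\qquad D=\int\operatorname{dist}\big(\cdot,\{y_1,\dots,y_k\}\big)\,d\nu .$$
These quantities are continuous in $(\nu,\omega)$, with the weak topology on measures. Call $(\nu,\omega)$ *balanced* if $w_1=\dots=w_k$ and all $b_i=0$.

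**Proposition 5.1.** *There are $\delta,c_1>0$ such that, if $(\nu_u,\omega)$ is balanced and $D\le\delta$, then*
$$\mathcal E(u)\ge k+c_1D^2 .$$

*Proof.* Otherwise there is a sequence of balanced pairs with $D\to0$ and $\mathcal E(u)\le k+o(D^2)$. Note that $D>0$, since $\nu_u$ has no atoms. We suppress the sequence index and pass to subsequences freely.

We may assume $y_i\to\bar y_i$, and normalize so that $\int u_+^{2^*}=k\beta$. Then
$$\mathcal E(u)=k\left(\frac{\|u\|^2}{k\beta}\right)^{n/2m},\qquad u_+^{2^*}dv_g\rightharpoonup\beta\sum_i\delta_{\bar y_i}. \tag{11}$$
In particular $\|u\|^2\le k\beta+o(1)$.

*Step 1: decomposition.* Let $u_\infty$ be the weak limit, and put $f=u-u_\infty$. By Rellich's theorem,
$$\|u\|^2=\|u_\infty\|^2+\int|\nabla^mf|^2+o(1).$$
Let $\zeta_i$ be fixed cutoffs with disjoint and arbitrarily small supports, equal to 1 near $\bar y_i$. By (11), $\liminf\int(\zeta_if)_+^{2^*}\ge\beta$. So (F1) gives
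$$\int\zeta_i^2|\nabla^mf|^2=\|\zeta_if\|^2+o(1)\ge\beta-o(1).$$
It follows that $u_\infty=0$ and $|\nabla^mu|^2dv_g\rightharpoonup\beta\sum\delta_{\bar y_i}$.

Hence $u-\sum\zeta_iu\to0$ in $H$. Each $\zeta_iu$, read in normal coordinates at $\bar y_i$, is an optimizing sequence for the Euclidean Sobolev inequality. By (F1),
$$u=\sum_iW_{\xi_i^0,\mu_i^0}+o(1)\ \text{ in }H,\qquad \xi_i^0\to\bar y_i,\quad \mu_i^0\to0 .$$

Now minimize $\|u-\sum a_iW_{\xi_i,\mu_i}\|$ over
$$|a_i-1|\le\tfrac12,\qquad|\log(\mu_i/\mu_i^0)|\le1,\qquad d(\xi_i,\xi_i^0)\le\mu_i^0 .$$
The minimum tends to zero. Distinct parameters give distinct Euclidean bubbles. Rescaling therefore shows that $a_i\to1$, $\mu_i/\mu_i^0\to1$ and $d(\xi_i,\xi_i^0)=o(\mu_i^0)$. So the minimum is attained in the interior. With $W_i=W_{\xi_i,\mu_i}$, we obtain
$$u=\sum_ia_iW_i+v,\qquad\|v\|\to0,\qquad v\perp W_i,\ \partial_\mu W_i,\ \partial_\xi W_i .$$
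Put $\Theta=\|v\|^2+\sum_i\vartheta(\mu_i)$.

*Step 2: the quadratic term.* We claim that
$$p\sum_i\int W_i^{p-1}v^2\le(1-\gamma+o(1))\|v\|^2. \tag{12}$$
Assume $v\ne0$. Rescale $v/\|v\|$ at $(\xi_i,\mu_i)$, and let $f_i\in\dot H^m(\mathbb R^n)$ be the weak limit.

After rescaling, $W_i$, $\mu_i\partial_\mu W_i$ and $\mu_i\partial_\xi W_i$ converge strongly to $B$ and its parameter derivatives. So $f_i$ satisfies the orthogonality conditions of (F2).

Pairing $v/\|v\|$ with sums of rescaled test functions, which have disjoint supports, gives $\sum_i\|\nabla^mf_i\|_2^2\le1$. Finally,
$$\|v\|^{-2}\int W_i^{p-1}v^2\to\int B^{p-1}f_i^2,$$
by Rellich's theorem on bounded sets and Hölder's inequality outside them. Now (F2) gives (12).

*Step 3: expansion.* The centres stay apart. By Lemma 3.3, for $i\neq j$,
$$\langle W_i,W_j\rangle=\int(W_i^p+R_i)W_j=O\big((\mu_i\mu_j)^{\frac{n-2m}2}\big)=o(\Theta).$$
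Therefore
$$\|u\|^2\ge\beta\sum_i a_i^2+c\sum_i\vartheta(\mu_i)+\|v\|^2-o(\Theta). \tag{13}$$

On the support of $\chi_i$, write $u=a_iW_i+h_i$. There $h_i-v=O(\sum_j\mu_j^{(n-2m)/2})=o(\Theta^{1/2})$ uniformly. Orthogonality gives $\int W_i^pv=-\int R_iv=o(\Theta)$. Also $(1-\chi_i)W_i^p=O(\mu_i^{(n+2m)/2})$. Hence $\int\chi_iW_i^ph_i=o(\Theta)$.

Let $M_i=\int\chi_iu_+^{2^*}$. Taylor's formula gives
$$M_i\le a_i^{2^*}\beta+\frac{2^*p}2\,a_i^{2^*-2}\int W_i^{p-1}v^2+o(\Theta).$$
Since $S\beta^{2/2^*}=\beta$, concavity yields
$$SM_i^{2/2^*}\le a_i^2\beta+p\int W_i^{p-1}v^2+o(\Theta). \tag{14}$$

The remaining mass is
$$\int\Big(1-\sum_i\chi_i\Big)u_+^{2^*}=O\Big(\sum_i\mu_i^n+\|v\|^{2^*}\Big)=o(\Theta).$$
The $M_i$ are equal because the pair is balanced. So $M_i=\beta-o(\Theta)$. Sum (14) over $i$ and compare with (12) and (13). We obtain $\|u\|^2\ge k\beta+c\Theta$. By (11),
$$\mathcal E(u)\ge k+c\,\Theta .$$

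*Step 4: comparison with $D$.* Let $D'=\int\operatorname{dist}(\cdot,\{\xi_1,\dots,\xi_k\})\,d\nu_u$. The decomposition of $u$ gives
$$D'\le C\Big(\sum_i\mu_i+\|v\|^{2^*}\Big)\le C\Theta^{1/2}.$$
The equation $b_i=0$ reads $w_i(y_i-\xi_i)=\int\chi_i(z-\xi_i)\,d\nu_u$, and $w_i\to1/k$. Hence $|y_i-\xi_i|\le CD'$, and so $D\le C\Theta^{1/2}$.

Thus $\mathcal E(u)\ge k+cD^2$, a contradiction. ∎

We decrease $\delta$ so that $D\le\delta$ also implies $\sum_i w_i\ge\frac12$, for every probability measure.

## 6. Proof of Theorem 3.2

Let $\eta=C_0k^{-1/n}<\frac12$. Suppose that no solution has $\mathcal E(u)\in\frac12\mathbb Z+(0,\eta]$. By Lemma 3.1, there is no Palais–Smale level in $(k,k+\eta]$.

Fix $0<\varepsilon<\min(\eta,c_1\delta^2)$. On the unit sphere of $H$, the gradient of $\mathcal E$ is bounded away from zero on $\{k+\varepsilon\le\mathcal E\le k+\eta\}$. Follow the negative gradient flow until it reaches the level $k+\varepsilon$, and extend by homogeneity. This gives a continuous retraction
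$$\Phi:\{\mathcal E\le k+\eta\}\to\{\mathcal E\le k+\varepsilon\},\qquad\mathcal E\circ\Phi\le\mathcal E .$$
By Proposition 4.2(1), $\Phi\circ F$ is defined for all $0<\mu\le\bar\mu$.

**An equivariant map.** For $(x,\tau,\omega)\in M^k\times\Sigma_k\times K$, evaluate $w_i$, $b_i$ and $D$ at the pair $(\nu_{\Phi(F(x,\tau,\mu))},\omega)$. Define
$$\Psi_\mu(x,\tau,\omega)=\Big([\pi(x_i)]_{i\le k},\ [w_i]_{i\le k},\ (b_i)_{i\le k}\Big).$$
Square brackets denote the class of a $k$-tuple modulo constant tuples. The target is a vector space $\mathbb V$ of dimension $(n-1)(k-1)+(k-1)+nk$. This is also the dimension of the source.

The group $\Gamma=\mathfrak S_k\times\mathcal G$ acts on the source, with $\mathfrak S_k$ permuting the pairs $(x_i,\tau_i)$ and $\mathcal G$ acting on $\omega$. It acts linearly on $\mathbb V$: the factor $\mathfrak S_k$ permutes the entries of the first component, and $\mathcal G$ permutes those of the other two. The map $\Psi_\mu$ is equivariant, and $D$ is invariant.

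Let $\mathcal N$ be the open subset of the source where the $x_i$ are distinct interior points and all $\tau_i>0$. It is a manifold without boundary, and $\Gamma$ acts freely on it.

**Location of the zeros.** Suppose that $\Psi_\mu=0$ and $D\le\delta$ at some point. Proposition 5.1 gives
$$k+c_1D^2\le\mathcal E(\Phi(F))\le\min\{k+\varepsilon,\ \mathcal E(F)\}.$$
So $D<\delta$ and $\mathcal E(F)\ge k$. By Proposition 4.2(2) the point lies in $\mathcal N$, and by Proposition 4.2(3) we have $\mu\ne\bar\mu$.

Put $\mathcal N_\mu=\mathcal N\cap\{D<\delta\}$. We have shown that, as $\mu$ ranges over any compact subinterval of $(0,\bar\mu]$, the zeros of $\Psi_\mu$ in $\mathcal N_\mu$ form a compact set.

Regard $\Psi_\mu$ as a section of the vector bundle
$$(\mathcal N_\mu\times\mathbb V)/\Gamma\to\mathcal N_\mu/\Gamma,$$
whose rank equals the dimension of its base. Its mod 2 intersection number with the zero section is then defined, and is independent of $\mu$. It is $0$ at $\mu=\bar\mu$, where there are no zeros. We show that it is $1$ for small $\mu$.

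**The count for small $\mu$.** When $C_0k\mu\le\varepsilon$ we have $\Phi(F)=F$. Consider zeros in $\mathcal N_\mu$ with $\mu\to0$. Along a subsequence they converge to some $(x,\tau,\omega)$, and $\nu_F\rightharpoonup\nu$.

Since $U\asymp\overline W$, the measure $\nu$ is supported in $\{x_1,\dots,x_k\}$. The pair $(\nu,\omega)$ is balanced, with $w_i\ge1/(2k)$. So each of the $k$ disjoint supports of the $\chi_i$ contains exactly one atom. The equation $b_i=0$ forces this atom to be $y_i(\omega)$. After relabelling the pairs $(x_i,\tau_i)$, we have $x_i=y_i(\omega)$.

For centres near $x_0$, Lemma 3.3 gives $\|U-W\|=\|P^{-1}R\|\to0$. Therefore $\nu_F\rightharpoonup\sum\tau_i\delta_{x_i}$, locally uniformly on configurations of distinct points near $x_0$. In particular, the limit point has $\tau_i=1/k$. Near that point, $\Psi_\mu$ converges uniformly to the smooth map
$$\Psi_0(x,\tau,\omega)=\Big([\pi(x_i)],\ [\tau_i],\ \big(\tau_i(x_i-y_i(\omega))\big)\Big).$$

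At a zero of $\Psi_0$, all the $\pi(y_i(\omega))$ are equal. Average $y_i$ over the leaves below a vertex $v$ of depth $l$, and subtract the corresponding average for its sibling. The result is $2r_13^{-l}\omega_v$. Hence $\pi(\omega_v)=0$, that is, $\omega_v=\pm e_n$ for every $v$.

Conversely, each such $\omega$ gives a zero of $\Psi_0$. There are $2^{k-1}=|\mathcal G|$ of them, and $\mathcal G$ acts freely. So the possible limit points, with all their relabellings, form a single $\Gamma$-orbit.

These zeros are nondegenerate. A vector $(\dot x,\dot\tau,\dot\omega)$ in the kernel of $d\Psi_0$ has $\dot\tau=0$ and $\dot x_i=\dot y_i$, and all the $\pi(\dot y_i)$ are equal. The same averaging gives $\pi(\dot\omega_v)=0$. Since $\dot\omega_v\perp e_n$, we get $\dot\omega=0$, and then $\dot x=0$.

Fix a small ball about one of these zeros, with disjoint $\Gamma$-translates. For small $\mu$ the ball lies in $\mathcal N_\mu$, and its translates contain all the zeros of $\Psi_\mu$ in $\mathcal N_\mu$. By uniform convergence, $\Psi_\mu$ has degree $\pm1$ on the ball. The intersection number is therefore $1$.

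This contradiction proves Theorem 3.2, and with it Theorems 2 and 4. ∎

## References

[BB] A. Bahri, H. Brezis, Non-linear elliptic equations on Riemannian manifolds with the Sobolev critical exponent, in *Topics in Geometry*, Birkhäuser, 1996.

[BC] A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, *Comm. Pure Appl. Math.* 41 (1988).

[BL] H. Brezis, Y.Y. Li, Some nonlinear elliptic equations have only constant solutions, *J. Partial Differential Equations* 19 (2006).

[Ca] L. Carletti, Attaining the optimal constant for higher-order Sobolev inequalities on manifolds via asymptotic analysis, arXiv:2408.09234.

[CM] H. Chen, L. Ma, Positive solutions of Yamabe-type equations with general potentials, arXiv:2610.34417.

[CWY] W. Chen, J. Wei, S. Yan, Infinitely many solutions for the Schrödinger equations in $\mathbb R^N$ with critical growth, *J. Differential Equations* 252 (2012).

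[D1] O. Druet, From one bubble to several bubbles: the low-dimensional case, *J. Differential Geom.* 63 (2003).

[D2] O. Druet, Compactness for Yamabe metrics in low dimensions, *Int. Math. Res. Not.* (2004).

[DRW] O. Druet, F. Robert, J. Wei, The Lin–Ni's problem for mean convex domains, *Mem. Amer. Math. Soc.* 218 (2012); arXiv:1103.3811.

[FHR] V. Felli, E. Hebey, F. Robert, Fourth order equations of critical Sobolev growth. Energy function and solutions of bounded energy in the conformally flat case, arXiv:math/0206068.

[GJMS] C.R. Graham, R. Jenne, L. Mason, G. Sparling, Conformally invariant powers of the Laplacian I, *J. London Math. Soc.* 46 (1992).

[GP] M. Grossi, F. Pacella, Positive solutions of nonlinear elliptic equations with critical Sobolev exponent and mixed boundary conditions, *Proc. Roy. Soc. Edinburgh A* 116 (1990).

[Gr] M. Gromov, Isoperimetry of waists and concentration of maps, *Geom. Funct. Anal.* 13 (2003).

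[H1] E. Hebey, Sharp Sobolev inequalities of second order, *J. Geom. Anal.* 13 (2003).

[H2] E. Hebey, The Lin–Ni's conjecture for vector-valued Schrödinger equations in the closed case, *Commun. Pure Appl. Anal.* 9 (2010).

[HRW] E. Hebey, F. Robert, Y. Wen, Compactness and global estimates for a fourth order equation of critical Sobolev growth arising from conformal geometry, *Commun. Contemp. Math.* 8 (2006).

[Lie] E.H. Lieb, Sharp constants in the Hardy–Littlewood–Sobolev and related inequalities, *Ann. of Math.* 118 (1983).

[Lio] P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case I, II, *Rev. Mat. Iberoamericana* 1 (1985).

[LN] C.-S. Lin, W.-M. Ni, On the diffusion coefficient of a semilinear Neumann problem, in *Lecture Notes in Math.* 1340, Springer, 1988.

[LZ] Y.Y. Li, M. Zhu, Yamabe type equations on three-dimensional Riemannian manifolds, *Commun. Contemp. Math.* 1 (1999).

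[Ma] S. Mazumdar, Struwe's decomposition for a polyharmonic operator on a compact Riemannian manifold with or without boundary, arXiv:1603.07953.

[PT] D. Pierotti, S. Terracini, On a Neumann problem with critical exponent and critical nonlinearity on the boundary, *Comm. Partial Differential Equations* 20 (1995).

[RV] F. Robert, J. Vétois, Blowing-up solutions for second-order critical elliptic equations: the impact of the scalar curvature, arXiv:1912.09376.

[RW] O. Rey, J. Wei, Arbitrary number of positive solutions for an elliptic problem with critical nonlinearity, *J. Eur. Math. Soc.* 7 (2005).

[So] P. Souplet, The proof of the Lane–Emden conjecture in four space dimensions, *Adv. Math.* 221 (2009).

[Th] P.-D. Thizy, The Lin–Ni conjecture in negative geometries, *J. Differential Equations* 260 (2016).

[VW] J. Vétois, S. Wang, Infinitely many solutions for cubic nonlinear Schrödinger equations in dimension four, *Adv. Nonlinear Anal.* 8 (2019).

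[WWY1] L. Wang, J. Wei, S. Yan, A Neumann problem with critical exponent in nonconvex domains and Lin–Ni's conjecture, *Trans. Amer. Math. Soc.* 362 (2010).

[WWY2] L. Wang, J. Wei, S. Yan, On Lin–Ni's conjecture in convex domains, *Proc. London Math. Soc.* 102 (2011).

[WX] J. Wei, X. Xu, Uniqueness and a priori estimates for some nonlinear elliptic Neumann equations in $\mathbb R^3$, *Pacific J. Math.* 221 (2005).

[WXY] J. Wei, B. Xu, W. Yang, On Lin–Ni's conjecture in dimensions four and six, arXiv preprint, 2015.

[Z] M. Zhu, Uniqueness results through a priori estimates I. A three-dimensional Neumann problem, *J. Differential Equations* 154 (1999).
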